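\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\og}{\overline{g}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{Tr}}

\begin{document}

\begin{center}
{\large\textbf{The Components of the Space of Initial Data Sets\\ in Higher Dimensions}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We classify the path components of the space of asymptotically flat vacuum initial data, with no assumption on the mean curvature, in dimensions $5\leq n\leq 10$. They correspond to the elements of a bordism group introduced by Stolz. We also show that the space of such data on $\mathbb{R}^{n}$ is disconnected whenever $n\geq 8$ and $n\equiv 0,1,2,4$ mod $8$. The main tool is an explicit path, preserving the dominant energy condition, from an initial data set to a conformal multiple of its Jang graph.
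\end{abstract}

\section{Introduction}

Smith and Weinstein [28] asked whether the space of initial data for the vacuum Einstein equations is connected. The question matters because neither time evolution nor a continuity argument can lead from one component to another. An initial data set on an $n$-manifold is a pair $(g,k)$ consisting of a Riemannian metric and a symmetric 2-tensor. Its energy and momentum densities are given by
\[
2\mu=R+(\tr_{g}k)^{2}-|k|^{2},\qquad J=\dv_{g}(k-(\tr_{g}k)g).
\]
The data are vacuum if $\mu$ and $J$ vanish, and satisfy the dominant energy condition if $\mu\geq|J|$.

Let $X$ be a closed, connected, oriented $n$-manifold, and let $\mathcal{D}(X)$ be the space of smooth data on $X$ with $\mu>|J|$. Remove a point $o$, and give $M=X-\{o\}$ the coordinates $x=z/|z|^{2}$ at infinity, where $z$ is a chart centered at $o$. Fix $0<\alpha<1$ and $\frac{n-2}{2}<q<n-2$. Smooth data on $M$ are asymptotically flat if
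\[
g_{ij}-\delta_{ij}\in C^{2,\alpha}_{-q},\qquad k_{ij}\in C^{1,\alpha}_{-1-q}.
\]
These weighted norms define the topology, and $\mathcal{V}(M)$ denotes the subspace of vacuum data.

Marques [21] proved that the maximal ($\tr_{g}k=0$) data in $\mathcal{V}(\mathbb{R}^{3})$ form a path connected set, improving on [28]. Hirsch and Lesourd [18] obtained a version with a horizon boundary. Without the maximal condition one has the following obstruction, in which $\widehat{\alpha}(X)\in KO_{n}$ is the index of the Dirac operator.\medskip

\textbf{Theorem 1.1 (Gl\"ockle [14]).} \textit{If $X$ is spin and $\widehat{\alpha}(X)\neq 0$, then for large constants $\lambda$ the data $(g,\lambda g)$ and $(g,-\lambda g)$ lie in different components of $\mathcal{D}(X)$.}\medskip

Further obstructions appear in [1] and [15], and Gicquaud and Gl\"ockle [13] have recently studied the topology of the space of vacuum data. The homotopy classes constructed in [1], [14] consist of data for which $k$ is a constant multiple of $g$, and such data meet at most two components. Our aim is to find all of the components.

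Let $X\to B\to BSO$ be the second Moore--Postnikov stage of the stable tangent bundle, so that $X\to B$ is 2-connected. If $X$ is spin then $B=BSpin\times B\pi_{1}X$. Stolz's group $R_{n}(X)$ ([29], [24]) consists of classes of pairs $(N,h)$, where $N$ is a compact $n$-manifold with a $B$-structure and $h$ is a metric of positive scalar curvature on $\partial N$. The sum is disjoint union. A pair is zero if $N$ is $B$-bordant, relative to its boundary, to a manifold over which $h$ extends with positive scalar curvature. Such extensions are always required to be products near the boundary. We prove the following.\medskip

\textbf{Theorem 1.2.} \textit{If $5\leq n\leq 10$ then there are bijections}
\[
\pi_{0}\mathcal{V}(M)\cong\pi_{0}\mathcal{D}(X)\cong R_{n}(X).
\]
\textit{If $\Omega\subset X$ is a compact region, the class $[\Omega,h]$ corresponds to data which contract in $\Omega$ and expand outside of $\Omega$, the two parts being joined by a long cylinder over $(\partial\Omega,h)$.}\medskip

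\textbf{Theorem 1.3.} \textit{Let $n\geq 8$. Then $\mathcal{V}(\mathbb{R}^{n})$ has infinitely many components if $n\equiv 0,4$ mod $8$, and at least two if $n\equiv 1,2$ mod $8$. Only the component of the Euclidean data contains maximal data.}\medskip

\textbf{Remark 1.4.} \textit{The bound $n\leq 10$ enters only through Lemma 5.1, and we do not know how to remove it. Nor do we compute the groups $R_{n}(X)$, which is a problem about scalar curvature alone.}\medskip

The method comes from Khuri's paper [19] on a Penrose-like inequality. There, following Schoen and Yau [25], general data are replaced by a Jang graph which blows up over the horizons. The graph is cut at a large height $T$, and the divergence term in its scalar curvature is absorbed by a conformal factor. We use this idea, but none of the statements of [19]. For our purpose it is not enough to replace the data: they must be joined to the new data by a path in $\mathcal{D}(X)$. The new observation is that such a path exists if the conformal factor is built from a solution of the linear equation (3.1). We also need the following surgery results.\medskip

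\textbf{Theorem 1.5.} \textit{(a) ([17], [12]) If an $n$-dimensional bordism is built on its incoming boundary from handles of index at most $n-3$, then any metric of positive scalar curvature on that boundary extends over the bordism with positive scalar curvature.}

\textit{(b) ([29], [24]) If $n\geq 5$, $N\to B$ is 2-connected, and $[N,h]=0$, then $h$ extends over $N$ with positive scalar curvature.}\medskip

The proof has four steps. The path to the Jang graph is constructed in Sections 2 and 3. In Section 4 we assign a component of $\mathcal{D}(X)$ to each element of $R_{n}(X)$. In Section 5 we invert this map by finding necks in the Jang graph. In Section 6 we pass to vacuum data, by exchanging matter for gravitational waves.

\section{The Jang Graph}

Let $n\geq 3$, and set $c=\frac{1}{n-1}$, $c'=1-c$, $\sigma=\frac{1+c}{2}$. Let $(g,k)\in\mathcal{D}(X)$ with $\mu-|J|\geq 2\delta>0$. For a function $f$ write $\og=g+df^{2}$ and $W=\sqrt{1+|\nabla f|_{g}^{2}}$. We regularize Jang's equation as follows:
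\begin{equation}
\og^{ij}\Big(\frac{\nabla_{ij}f}{W}-k_{ij}\Big)=\frac{2\tau f}{W}.
\end{equation}
This differs from the regularization in [25] by the factor $2/W$, which will be essential.\medskip

\textbf{Lemma 2.1.} \textit{For $0<\tau\leq 1$, equation (2.1) has a unique smooth solution, which depends continuously on $(g,k)$. It satisfies $|\tau f|+|\Delta_{\og}f|\leq C(n)\sup|k|$.}\medskip

\textit{Proof.} The maximum principle gives uniqueness and the bound for $\tau f$. Hence the mean curvature $H$ of the graph is bounded, as is $\Delta_{\og}f=H/W$. Let $\nu$ be the upward normal and $\nu_{0}=1/W$. Since vertical translation is an isometry,
\[
\Delta_{\og}\nu_{0}+(|\mathrm{II}|^{2}+\mathrm{Ric}(\nu,\nu))\nu_{0}=-\langle dH,df\rangle_{\og}.
\]
Here $H=\tr_{g}k-k(\nu,\nu)+2\tau f\nu_{0}$. The vector $\overline{\nabla}f$ has horizontal part $O(\nu_{0})$, and the derivative of $\nu$ along it is $\overline{\nabla}\nu_{0}$. Thus $\Delta_{\og}\nu_{0}\leq C\nu_{0}+C|d\nu_{0}|_{\og}$. As in [20], consider a minimum of $\log\nu_{0}-Kf$. There $K^{2}|df|_{\og}^{2}\leq C(1+K)$, so $\nu_{0}^{2}=1-|df|_{\og}^{2}\geq 1/2$ if $K$ is large. This bounds $W$ in terms of $\tau$, and standard quasilinear estimates apply. The linearization is invertible by the maximum principle, so the continuity method, applied to $tk$, yields the solution. Q.E.D.\medskip

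Until the end of Section 3, all norms and derivatives refer to $\og$ unless marked otherwise. As in [3], we regard the data as a graph in a static spacetime. Let $f$ and $s>0$ be any functions with $s|df|<1$, and put
\[
v=df=ae_{1},\qquad a=|v|,\qquad A=sa,\qquad b=1-A^{2},\qquad \xi=-d\log s,
\]
where $e_{1}$ is an arbitrary unit vector if $v=0$. The graph $t=f$ in the spacetime metric $\gamma=s^{-2c}(\og-s^{2}dt^{2})$ has induced metric $g'=s^{-2c}(\og-s^{2}v^{2})$. Let $h'$ be its second fundamental form. Given a symmetric tensor $P$, define $k'$ by
\[
\pi=(k'-h')-\tr_{g'}(k'-h')\,g',\qquad \pi^{ij}\,dV_{g'}=s^{2c-1}P^{ij}\,dV_{\og},
\]
where the indices of $\pi$ are raised with $g'$. We denote the data $(g',k')$ by $\mathsf{D}(s,f,P)$. Let $P_{\perp}$ be the restriction of $P$ to $e_{1}^{\perp}$, with trace free part $P^{\circ}$, and set
\begin{align*}
\ell_{s}(P)&=c\tr P+c's^{2}P(v,v),\\
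2Q_{s}(P)&=c'bP_{11}^{2}+2|P_{1\perp}|^{2}-2cP_{11}\tr P_{\perp}+b^{-1}|P^{\circ}|^{2}.
\end{align*}

\textbf{Lemma 2.2.} \textit{The data $\mathsf{D}(s,f,P)$ lie in $\mathcal{D}(X)$ if and only if $\mathcal{E}>|\mathcal{J}|$, where}
\begin{align}
\mathcal{E}&=\tfrac12\overline{R}-\dv\xi-\tfrac{c'}{2}|\xi|^{2}-\dv(sP(v))-Q_{s}(P),\\
\mathcal{J}&=s\overline{G}(v)-c's\big(\langle\xi,v\rangle\xi-\tfrac12|\xi|^{2}v\big)+s\dv(P/s)-\ell_{s}(P)\xi+sQ_{s}(P)v,
\end{align}
\textit{and $\overline{R}$, $\overline{G}$ are the scalar curvature and Einstein tensor of $\og$.}\medskip

\textit{Proof.} Let $\mathbf{n}$ be the future unit normal of the graph, so that $\mathbf{n}\,dV_{g'}=(s^{-2}\partial_{t}+v)\,dV_{\og}$. For $Z=N\mathbf{n}+Z^{\top}$ put $\mathcal{T}(Z)=N\mu'+J'(Z^{\top})$. If $G$ is the Einstein tensor of $\gamma$, the Gauss and Codazzi equations give
\[
\mathcal{T}(Z)=G(\mathbf{n},Z)+\dv_{g'}(\pi(Z^{\top}))-\tfrac12\pi^{ij}(\mathcal{L}_{Z}\gamma)_{ij}-\tfrac{N}{2}\big(|\pi|_{g'}^{2}-c(\tr_{g'}\pi)^{2}\big).
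\]
The last bracket equals $2s^{2c}Q_{s}(P)$. The usual formulas for a static metric are $G_{ti}=0$ and
\[
s^{-2}G_{tt}=\tfrac12\overline{R}-\dv\xi-\tfrac{c'}{2}|\xi|^{2},\qquad G_{ij}=\overline{G}_{ij}-c'\big(\xi_{i}\xi_{j}-\tfrac12|\xi|^{2}\og_{ij}\big).
\]
For the Killing field $\partial_{t}$, the tangential part is dual to $-s^{2-2c}v$, and we find $\mathcal{T}(\partial_{t})dV_{g'}=\mathcal{E}\,dV_{\og}$. For a vector field $Y$ on $X$, the tangential part is dual to $s^{-2c}\og(Y,\cdot)$, and on the graph
\[
\tfrac12\mathcal{L}_{Y}\gamma=s^{-2c}\big(\tfrac12\mathcal{L}_{Y}\og+\xi(Y)(c\og+c's^{2}v^{2})\big).
\]
This gives $\mathcal{T}(Y)dV_{g'}=s^{-1}\mathcal{J}(Y)dV_{\og}$. Finally, $\mu'>|J'|$ means that $\mathcal{T}$ is positive on future causal vectors, and $\partial_{t}+Y$ is causal exactly when $|Y|\leq s$. Q.E.D.\medskip

Two special cases will be used. First let $f$ solve (2.1) and set $\vartheta=\tau f$. When $s=1$ we have $g'=g$ and $h'=\nabla^{2}_{g}f/W$, so that $(g,k)=\mathsf{D}(1,f,p)$ for a unique $p$. The corresponding densities satisfy $\mathcal{E}_{0}>|\mathcal{J}_{0}|$ and $\mathcal{E}_{0}=\mu-J(\nabla_{g}f/W)\geq 2\delta$. Moreover $\ell_{1}(p)=W\og^{ij}(h'-k)_{ij}$, so Jang's equation reads
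\begin{equation}
\ell_{1}(p)=2\vartheta.
\end{equation}
Second, for functions $w$ and $\Lambda$, consider the umbilic data $\mathsf{U}(\og,w,\Lambda)=\mathsf{D}(e^{-w},0,\Lambda\og)$, whose metric is $e^{2cw}\og$. For a vector field $Z$ write
\[
S(\og,Z)=\tfrac12\overline{R}-\dv Z-\tfrac12|Z|^{2},\qquad S(\og,w)=S(\og,\nabla w).
\]
For these data $\mathcal{E}=S(\og,w)+\frac{c}{2}|dw|^{2}+\sigma\Lambda^{2}$ and $\mathcal{J}=d\Lambda-c\Lambda dw$. They therefore lie in $\mathcal{D}(X)$ if
\begin{equation}
S(\og,w)+\tfrac12\Lambda^{2}-|d\Lambda|>0.
\end{equation}

\section{The Path to the Jang Graph}

Let $V=p(v)-\vartheta v$. The operator $\Delta+2V\cdot\nabla$ annihilates constants, so its adjoint has principal eigenvalue zero. Hence there is a function $y>0$ with
\begin{equation}
\Delta y-2\dv(yV)=0.
\end{equation}
Put $w=\frac12\log y$, and for $t\geq 0$ define
\[
s=(1+ty)^{-1/2},\qquad m=1-s^{2},\qquad r=mV.
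\]
Then $\xi=m\,dw$. Since $m=ts^{2}y$ and $\dv(y(V-dw))=0$, we have
\begin{equation}
\dv(r-\xi)=2|\xi|^{2}-2\langle r,\xi\rangle.
\end{equation}
Fix a smooth function $\eta$ with $\eta(x)=1$ for $x\leq 1$, $\eta(x)=2/x$ for $x\geq 4$, and $\varkappa:=-x\eta'/\eta\in[0,1]$. Note that $\eta\leq 2/x$ and $|\eta'|\leq\eta^{2}$. Given $T\geq 1$, let $\beta(f)\in[0,\tau T]$ equal $\tau T$ for $|f|\leq T$, vanish for $|f|\geq 2T$, and satisfy $|\beta'|\leq 2\tau$. The path is
\begin{equation}
d_{t}=\mathsf{D}(s,f,sp+\Lambda\og),\qquad \Lambda=\frac{m\vartheta}{s}\,\eta\Big(\frac{\beta}{s}\Big).
\end{equation}
It starts at $d_{0}=(g,k)$.\medskip

\textbf{Theorem 3.1.} \textit{Let $T$ be large depending on $n$ and $\delta$, and then let $\tau$ be small; one choice works for a compact family of data. Then $S(\og,w)>\delta$ on $\{|f|\leq 3T\}$, and $d_{t}\in\mathcal{D}(X)$ for all $t$. For large $t$ we have $|d\Lambda|\leq 6(1+\Lambda^{2})/T$, the triple $(\og,-\log s,\Lambda)$ satisfies (2.5), and $d_{t}$ is joined in $\mathcal{D}(X)$ to $\mathsf{U}(\og,-\log s,\Lambda)$.}\medskip

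\textit{Proof.} We first compute the densities of $d_{t}$, for $t>0$. Set
\[
\omega=m\vartheta-s\Lambda,\qquad u=p(e_{1})-\vartheta e_{1},\qquad D=Q_{1}(p)-Q_{s}(sp+\Lambda\og),
\]
so that $r=mau$. Regarding $\Lambda$ as a function of $s$ and $f$, and using (2.4),
\begin{align}
d\Lambda&=\Lambda_{f}v+\big((1-\varkappa)\Lambda+2s\vartheta\eta\big)\xi,\\
\ell_{s}(sp+\Lambda\og)&=2s\vartheta+(1+c)\Lambda-c'A(r_{1}+a\omega).\nonumber
\end{align}
Also $s(sp+\Lambda\og)(v)=p(v)-r-\omega v$. Hence Lemma 2.2 and (3.2) give
\begin{equation}
\begin{split}
\mathcal{E}&=\mathcal{E}_{0}+E+\dv(\omega v),\\
\mathcal{J}&=s\mathcal{J}_{0}+I+\Lambda_{f}v+\big(c'Aa\omega+2s\vartheta(\eta-1)-\varkappa\Lambda\big)\xi,
\end{split}
\end{equation}
where, with $z=r_{1}-\xi_{1}$,
\[
E=D+(1+\sigma)|\xi|^{2}-2\langle r,\xi\rangle,\qquad I=A\big(\tfrac{c'}{2}|\xi|^{2}-D\big)e_{1}+c'(\Lambda+Az)\xi.
\]
To estimate $D$, observe that
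\begin{align*}
Q_{s}(sp+\Lambda\og)&=s^{2}Q_{s}(p)-s\Lambda\ell_{s}(p)-\tfrac12\Lambda^{2}\ell_{s}(\og),\\
2Q_{s}(p)&=\big(1+c+c'a^{2}(2-s^{2})\big)p_{11}^{2}-4\vartheta p_{11}+2|p_{1\perp}|^{2}+b^{-1}|p^{\circ}|^{2},
\end{align*}
where (2.4) was used to eliminate $\tr p_{\perp}$. The contribution of $p^{\circ}$ to $D$ is nonnegative. In terms of the positive definite form
\[
F(x,x')=\sigma x^{2}-c'xx'+\sigma x'^{2}=\tfrac12(x-x')^{2}+\tfrac{c}{2}(x+x')^{2},
\]
the remaining terms yield
\begin{equation}
D\geq\tfrac{c'}{2}(r_{1}+a\omega)^{2}+m|u_{\perp}|^{2}+mF(u_{1},\vartheta)+\sigma\Lambda^{2}-2\omega\vartheta.
\end{equation}
Let $s_{0}=s_{0}(n)\leq 1/2$ be a small constant to be fixed below, and assume $\varepsilon:=3\tau T<s_{0}$.

\textit{Points where $s\geq s_{0}$.} Here $\eta=1$ and $\omega=\varkappa=0$. We claim that $E\geq|I|$. With $U=mu_{1}$ we have $mF(u_{1},\vartheta)+\sigma\Lambda^{2}=m^{-1}(\sigma U^{2}-c'sU\Lambda+\sigma\Lambda^{2})$, and
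\[
b(\sigma U^{2}-c'sU\Lambda+\sigma\Lambda^{2})-m(\sigma r_{1}^{2}-c'Ar_{1}\Lambda+\sigma\Lambda^{2})=(1-a^{2})F(U,s\Lambda)\geq 0.
\]
Since also $ma^{2}\leq b$, it follows that
\[
D\geq D_{0}:=\tfrac{c'}{2}r_{1}^{2}+b^{-1}\big(|r_{\perp}|^{2}+\sigma r_{1}^{2}-c'Ar_{1}\Lambda+\sigma\Lambda^{2}\big).
\]
As $A<1$, the quantity $E-|I|$ increases with $D$, so we may take $D=D_{0}$. Completing squares gives $(1\pm A)(E\pm I_{1})=X_{\pm}+Y_{\pm}$, where
\[
X_{\pm}=bz^{2}+F(Az\mp\xi_{1},\Lambda),\qquad Y_{\pm}=b\sigma|\xi_{\perp}|^{2}+|r_{\perp}-(1\pm A)\xi_{\perp}|^{2}.
\]
In particular $E\geq|I_{1}|$. Two applications of the Cauchy--Schwarz inequality, together with $\sigma F(x,x')\geq\frac14(x-x')^{2}$, show that
\begin{align*}
\sqrt{E^{2}-I_{1}^{2}}&\geq\sum_{\pm}\sqrt{X_{\pm}Y_{\mp}/b}\\
&\geq\sum_{\pm}\Big(\tfrac12|Az\mp\xi_{1}-\Lambda||\xi_{\perp}|+|z||r_{\perp}-(1\mp A)\xi_{\perp}|\Big)\\
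&\geq\big(|Az-\Lambda|+2A|z|\big)|\xi_{\perp}|\geq|\Lambda+Az||\xi_{\perp}|\geq|I_{\perp}|.
\end{align*}
This proves the claim. Now $|\Lambda_{f}|\leq m\tau/s_{0}$, while $\mathcal{E}_{0}-s|\mathcal{J}_{0}|>(1-s)\mathcal{E}_{0}\geq m\delta$. Thus $\mathcal{E}>|\mathcal{J}|$ if $\tau\leq\delta s_{0}$.

\textit{Points where $s\leq s_{0}$.} We have $\Lambda_{f}=m\tau\eta/s+m\vartheta\eta'\beta'/s^{2}$. The first term is at most $2/T$ if $|f|\leq T$, and at most $|\Lambda|/T$ otherwise. The second vanishes unless $|f|\geq T$, and is then at most $4\Lambda^{2}/T$ in absolute value. So
\begin{equation}
|\Lambda_{f}|\leq 5(1+\Lambda^{2})/T.
\end{equation}
Wherever $\eta\neq 1$ we have $|\vartheta|\leq\varepsilon$. Therefore $|\omega|\leq\varepsilon$, $|s\omega_{s}|\leq C\varepsilon$, and $|\vartheta|\leq\varepsilon+2s|\Lambda|$. Since $\omega_{f}=m\tau-s\Lambda_{f}$, Lemma 2.1 gives
\[
|\dv(\omega v)|\leq C_{k}\varepsilon(1+|\xi|)+|\Lambda_{f}|.
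\]
Here $C$ depends only on $n$, and $C_{k}$ depends also on $\sup|k|$. Completing the square in $F$ gives $mF(u_{1},\vartheta)\geq\sigma r_{1}^{2}-C|\vartheta||r|$. With $\Theta=|r|^{2}+|\xi|^{2}+\Lambda^{2}$, inequality (3.6) then implies
\[
D\geq|r|^{2}+\sigma\Lambda^{2}-Cs\Theta-C\varepsilon(1+\Theta).
\]
The total coefficient of $\Lambda\xi$ in (3.5) is $c'-\varkappa$, whose absolute value is at most $c'$. Consequently
\begin{align*}
\mathcal{E}-|\mathcal{J}|\geq{}&\delta+|r-\xi|^{2}+\sigma(|\xi|^{2}+\Lambda^{2})-c'|\Lambda||\xi|\\
&-Cs\Theta-C_{k}\varepsilon(1+\Theta)-10(1+\Lambda^{2})/T.
\end{align*}
Because $\sigma-c'/2=c$, the first line is at least $\delta+c\Theta/3$. Choosing $s_{0}$, then $T$, and then $\tau$, we obtain
\begin{equation}
\mathcal{E}-|\mathcal{J}|\geq\tfrac{\delta}{2}+\tfrac{c}{6}\Lambda^{2}.
\end{equation}
Thus $d_{t}\in\mathcal{D}(X)$ for all $t$.

\textit{The end of the path.} On $\{|f|\leq 3T\}$ the formula for $Q_{1}(p)$ gives $Q_{1}(p)\geq|V|^{2}-C\varepsilon(1+|V|^{2})$. By (2.2) and (3.1),
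\[
S(\og,w)=\mathcal{E}_{0}+Q_{1}(p)-2\langle V,dw\rangle+\tfrac32|dw|^{2}+\dv(\vartheta v),
\]
and this exceeds $\delta$ there if $\tau$ is small.

Now fix $T$ and $\tau$, and let $t\to\infty$. Then $s\to 0$ and $\xi\to dw$ in $C^{1}$. Where $\beta\geq 4s$ we have $\varkappa=1$. Elsewhere $|f|\geq T$ and $|\Lambda|\geq m\tau T/(2s)$, which tends to infinity. So (3.4) and (3.7) give the stated bound for $d\Lambda$. Condition (2.5) follows on $\{|f|\leq 2T\}$ from $S(\og,w)>\delta$, and on the complement from $|\Lambda|\to\infty$.

Finally consider $\mathsf{D}(s,\lambda f,\lambda sp+\Lambda\og)$ for $0\leq\lambda\leq 1$. By Lemma 2.2 its densities differ from those of $d_{t}$ by at most $C's(1+\Lambda^{2})$, with $C'$ independent of $t$. In view of (3.8), these data lie in $\mathcal{D}(X)$ when $t$ is large. Q.E.D.

\section{Bands and Walls}

For a metric $g$ let $L_{g}=-2\Delta+\frac12R$. For a closed set $K$ let $\lambda(g,K)$ be the infimum of the Rayleigh quotient of $L_{g}$, over $W^{1,2}$ functions vanishing almost everywhere outside $K$. We have $S(g,2\log\phi)=L_{g}\phi/\phi$, and integration by parts gives
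\begin{equation}
\lambda(g,K)\geq\inf_{K}S(g,Z).
\end{equation}
This remains true if $Z$ jumps across a hypersurface, provided that its normal component is continuous.

Let $X_{\pm}\subset X$ be disjoint closed sets, possibly empty, and let $K$ be the closure of the complement of their union. We call $(g,X_{-},X_{+})$ a \textit{band} if for some $\kappa>0$
\[
\lambda(g,K)>\kappa^{2},\qquad \operatorname{dist}(X_{-},X_{+})>2\pi/\kappa.
\]
A band determines a component of $\mathcal{D}(X)$ in the following way. Consider the functions $\Lambda$ with $|d\Lambda|\leq\kappa^{2}+\Lambda^{2}/4$ and $\pm\Lambda\geq\Lambda_{*}$ on $X_{\pm}$. The first condition says that $\arctan(\Lambda/2\kappa)$ is $\frac{\kappa}{2}$-Lipschitz. Hence such functions exist for every $\Lambda_{*}$, and they form a convex set in this variable. If $\Lambda_{*}$ is large then $L_{g}-\kappa^{2}+\Lambda^{2}/4$ is positive, by Rellich's theorem. Its first eigenfunction provides a function $w$ satisfying (2.5), and the set of all such $w$ is convex. So the data $\mathsf{U}(g,w,\Lambda)$ lie in a single component.

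This component does not depend on $\kappa$. It is unchanged if $g$ varies continuously through bands, or if $X_{\pm}$ are enlarged so that the same $\kappa$ still works. By Theorem 3.1, with $\kappa^{2}=\delta/2$, \textit{the data $(g,k)$ lie in the component of the band $(\og,\{f\leq-2T\},\{f\geq 2T\})$.}

A \textit{wall} is a pair $(\Omega,h)$, where $\Omega\subset X$ is a smooth compact region and $h$ has positive scalar curvature on $\partial\Omega$. Choose a metric on $X$ which equals $h+d\rho^{2}$ on a long two-sided collar of $\partial\Omega$. Let $X_{+}$ and $X_{-}$ be the parts of $\Omega$ and of $X-\Omega$ outside the collar. This is a band, and we denote its component by $\mathcal{C}(\Omega,h)$. It is independent of the choices and invariant under isotopy, since collars are unique up to isotopy and the metrics extending a given collar form a convex set.\medskip

\textbf{Proposition 4.1.} \textit{For $n\geq 5$, every element of $R_{n}(X)$ is represented by a wall, and $\mathcal{C}(\Omega,h)$ depends only on $[\Omega,h]$. We thus obtain a map $\mathcal{C}:R_{n}(X)\to\pi_{0}\mathcal{D}(X)$.}\medskip

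\textit{Proof.} Suppose that $\Omega\subset\operatorname{int}\Omega'$, and that the region between the boundaries carries a metric of positive scalar curvature extending $h$ and $h'$. Then $[\Omega,h]=[\Omega',h']$. This region, with long collars added, is the set $K$ of a band. Enlarging $X_{-}$ gives the band of $(\Omega,h)$, and enlarging $X_{+}$ gives that of $(\Omega',h')$. Hence $\mathcal{C}(\Omega,h)=\mathcal{C}(\Omega',h')$ as well. By Theorem 1.5(a), we may therefore attach handles of index at most $n-3$, or remove handles of index at least $3$, without changing the class or the component.

In particular any class is represented by $(N,h)$, where $N$ has only handles of index at most $2$. Since $X\to B$ is 2-connected, the $B$-structure of $N$ is induced by a map to $X$ covered by a stable isomorphism of tangent bundles. Over a 2-complex this comes from an actual isomorphism, and so by [22] from an immersion. As $n\geq 5$, a generic immersion is injective on the 2-dimensional spine of $N$, and hence embeds a neighborhood of the spine. This proves the first assertion.

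Now take two walls in the same class. We may assume that both have only handles of index at most $2$, and by general position that they are disjoint. Extend their handle decompositions to $X$, and let $N$ be the union of all handles of index at most $2$. Since $2\leq n-3$, the walls may be replaced by $(N,h)$ and $(N,h')$. Both $\partial N\to N$ and $N\to X$ are 2-connected. Moreover $\partial N\times[0,1]$, with boundary metrics $h$ and $h'$, represents $[N,h']-[N,h]=0$. By Theorem 1.5(b) these metrics extend over $\partial N\times[0,1]$, and the first paragraph applies. Q.E.D.

\section{The Necks}

Here we show that $\mathcal{C}$ is bijective for $5\leq n\leq 10$. Let $\og,f,w,T$ be as in Theorem 3.1. We will increase $T$ when necessary, depending only on $\delta$.

We cut the Jang graph along a $\mu$-bubble in the sense of Gromov [16]; compare [23], where $\mu$-bubbles are also combined with surgery. Choose regular values $T<t_{1}<t_{2}<2T$ of $f$ with $t_{2}-t_{1}>T/2$. On $\{t_{1}<f<t_{2}\}$ let
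\[
\mathsf{h}=t+\sqrt{\delta}\tan\frac{\pi(2f-t_{1}-t_{2})}{2(t_{2}-t_{1})},
\]
where $t>0$ is now a small parameter. Then $|d\mathsf{h}|\leq(\delta+\mathsf{h}^{2})/10$. Fix $\Omega_{*}=\{2f\geq t_{1}+t_{2}\}$. By the barrier argument in [6], the functional
\[
\int_{\partial\Omega}e^{w}-\int(\chi_{\Omega}-\chi_{\Omega_{*}})\,\mathsf{h}e^{w}
\]
has a minimizer $\Omega_{t}$, which agrees with $\Omega_{*}$ outside a fixed compact subset of $\{t_{1}<f<t_{2}\}$. The next proof adapts the argument of Chodosh, Mantoulidis, and Schulze [7] to prescribed mean curvature.\medskip

\textbf{Lemma 5.1.} \textit{If $n\leq 10$ then $\Sigma_{t}=\partial\Omega_{t}$ is smooth for almost every $t$.}\medskip

\textit{Proof.} We may assume that $n\geq 8$, and absorb the weight into the metric. Comparison with unions and intersections shows that $\Omega_{t}$ increases with $t$. Blow-up sequences subconverge to area minimizing boundaries, smoothly on the regular set. The tangent cones at singular points are nonflat minimizing cones $C$. These form a compact family, have connected regular sets [2], and are translation invariant along subspaces (spines) of dimension at most $n-8$.

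On the regular part of the link of $C$, the bottom of the spectrum of $-\Delta-|\mathrm{II}|^{2}$ is at most $2-n$, by Zhu's extension [31] of Simons' estimate. Choose a compact connected smooth domain $\Gamma$ there, with first Dirichlet eigenvalue $\lambda_{1}\leq 3-n$ and eigenfunction $\phi>0$. By stability, the equation $x(n-3-x)=-\lambda_{1}$ has real roots $\gamma<\gamma'$, and $\gamma\geq\frac{n-3}{n-4}\geq\frac76$. For small $\theta>0$ the function
\begin{equation}
\big(|x|^{-\gamma}-\theta^{\gamma'-\gamma}|x|^{-\gamma'}\big)\phi
\end{equation}
is a Jacobi field on $\{\theta<|x|<1,\ x/|x|\in\Gamma\}$, which vanishes on the inner and lateral boundaries. This domain is strictly stable, so the maximum principle holds on it. Comparing with (5.1) and letting $\theta\to 0$, we see that a bounded nonnegative Jacobi field on $\operatorname{reg}C$ vanishes.

It follows that if two such cones $C$ and $C'+x$ bound nested regions, then $C'=C$ and $x$ lies in the spine. Indeed, blowing down and applying the maximum principle [26] gives $C'=C$. Then $x\cdot\nu$ is a bounded Jacobi field of one sign, and so is zero.

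For $r_{0}\leq\epsilon$, let $\mathcal{S}$ be the set of pairs $(x,t)$ such that, at every scale $r\leq r_{0}$, the rescaling of $\Sigma_{t}$ about $x$ is $\epsilon$-close in $B_{1/\epsilon}$ to a nonflat minimizing cone with vertex $x$. For fixed $\epsilon$, countably many such sets contain all singular points. Let $(x,t),(x',t')\in\mathcal{S}$ and $|x-x'|\leq r\leq r_{0}$. By compactness and the previous paragraph, the following hold with errors $o(1)$ as $\epsilon\to 0$. Both hypersurfaces are close at scale $r$ to the same cone, and $x'$ is within $o(1)r$ of an $(n-8)$-plane through $x$ which is independent of $x'$. Hence for small $\epsilon$ the points $x$ form a set of Hausdorff dimension at most $2.05$ ([27], Section 3.4).

Let $D(r)$ be the median of $r^{-1}\operatorname{dist}(\cdot,\Sigma_{t'})$ over $\Sigma_{t}\cap B_{r}(x)$. We claim that for small $\epsilon$ there are $c_{0},\theta_{0}>0$ such that, in this range of $r$,
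\begin{equation}
D(r)\geq c_{0}r|t-t'|,\qquad D(\theta r)\geq\theta^{-2.1}D(r)\ \text{ for some }\theta\in[\theta_{0},\tfrac12].
\end{equation}
Otherwise take a sequence of counterexamples, rescaled to $r=1$ and converging to a cone $C$. Over compact subsets of $\operatorname{reg}C$ the two hypersurfaces are ordered graphs. Their difference $u_{j}\geq 0$ satisfies $\mathcal{L}_{j}u_{j}\leq-c_{1}r_{j}|t_{j}-t_{j}'|$, where $\mathcal{L}_{j}$ converges smoothly to the Jacobi operator. Fix a compact set $Z\subset\operatorname{reg}C$ containing $\Gamma$ and more than three quarters of the area of $C\cap B_{1}$. Comparison on small balls gives $\inf_{Z}u_{j}\geq c_{2}r_{j}|t_{j}-t'_{j}|$, which yields the first inequality.

The weak Harnack inequality gives $\inf_{Z}u_{j}\geq c_{2}D_{j}(1)$. Now compare $u_{j}$ with the solution of $\mathcal{L}_{j}=0$ having the boundary values of (5.1), which converges to (5.1). Apply the weak Harnack inequality once more, at scale $\theta$. For large $j$ this gives $\inf_{\theta Z}u_{j}\geq c_{3}\theta^{-\gamma}D_{j}(1)$, with $c_{3}$ independent of $\theta$. Since $1+\gamma>2.1$, the second inequality holds for a fixed small $\theta$. This contradiction proves (5.2).

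As $D\leq 2$ in the given range, iterating (5.2) from $r_{0}$ yields $|t-t'|\leq C(r_{0})|x-x'|^{2.1}$. So the values of $t$ occurring in $\mathcal{S}$ form a set of dimension less than one. Q.E.D.\medskip

An \textit{upper neck} consists of a metric $g'$ and a wall $(\Omega,h)$ with the following properties. The metric $g'$ equals $\og$ outside a compact subset of $U=\{T<f<2T\}$, and $\lambda(g',\{|f|\leq 2T\})>\delta/2$. Also $\{f\geq 2T\}\subset\Omega\subset\{f>T\}$, and $\partial\Omega$ has a collar $\partial\Omega\times[-\frac{T}{10},\frac{T}{10}]$ in $U$ on which $g'=h+d\rho^{2}$. \textit{Lower necks} are defined in the same way with the interval $(-2T,-T)$, and the next lemma applies to them too.\medskip

\textbf{Lemma 5.2.} \textit{If $n\leq 10$ then an upper neck exists. Its metric is joined to $\og$ by metrics $g''$ which equal $\og$ outside $U$ and satisfy $\lambda(g'',\{|f|\leq 2T\})>\delta/2$.}\medskip

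\textit{Proof.} Let $\Omega$ be a minimizer with smooth boundary $\Sigma$ and outer normal $\nu$, so that $H+\partial_{\nu}w=\mathsf{h}$. Near $\Sigma$ write $\og=\psi^{2}dr^{2}+\gamma_{r}$, where $\psi|_{\Sigma}>0$ is a first eigenfunction of the stability operator on each component. Decompose a vector field as $Z=z\nu+Z^{\top}$, and let $\theta=H+z$, where $H$ is the mean curvature of the leaves. The Gauss equation and the variation formula for $H$ give
\begin{equation}
S(\og,Z)=\mathsf{E}(Z^{\top})-\nu(\theta)-\tfrac12\theta^{2}-\tfrac12|\mathrm{II}|^{2},
\end{equation}
where, with all operators taken on the leaves,
\[
\mathsf{E}(Y)=\tfrac12R_{\gamma_{r}}-\psi^{-1}\Delta\psi-\psi^{-1}\dv(\psi Y)-\tfrac12|Y|^{2}.
\]
For $Z=\nabla w$, stability says that $\nu(\theta-\mathsf{h})\geq 0$ on $\Sigma$. Hence $\mathsf{E}(\nabla^{\top}w)\geq 0.8\delta$ near $\Sigma$.

We next adjust $Z$ so that $\theta$ vanishes on $\Sigma$. In this paragraph integrals and Laplacians are weighted by $e^{w}$. Comparing $\Omega$ with the sets $\Omega-\{\chi>t'\}$ and integrating in $t'$ shows that $\int_{\Sigma}\chi\leq\int_{\Omega}(|d\chi|+\mathsf{h}\chi)$ for $\chi=\mathsf{h}_{-}\phi^{2}$. Here $\mathsf{h}_{-}$ is the negative part of $\mathsf{h}$, and $\phi$ is any smooth function. Consequently
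\[
\int_{\Sigma}\mathsf{h}_{-}\phi^{2}\leq\int_{\Omega\cap\{\mathsf{h}<0\}}\Big(2|d\phi|^{2}+\frac{\delta}{10}\phi^{2}\Big),
\]
and likewise for $\mathsf{h}_{+}$ on the other side of $\Sigma$. Take a smooth region between $\{|f|\leq 2T\}$ and $\{|f|\leq 3T\}$, and cut it along $\Sigma$. On each piece let $\phi>0$ be the first eigenfunction with $2\partial_{\nu}\phi=-\mathsf{h}\phi$ on $\Sigma$ and Neumann conditions elsewhere. The inequality shows that $2\Delta\phi\leq\delta\phi/10$. Thus $Z=\nabla(w+2\log\phi)$ has $S(\og,Z)\geq 0.9\delta$ and a continuous normal component, and $\theta=O(r)$.

Now stretch the metric near $\Sigma$, setting
\[
g''=a^{-2}\psi^{2}dr^{2}+\gamma_{r},\qquad Z''=a^{2}z\nu+a^{2}Z^{\top}+(1-a^{2})\nabla^{\top}w.
\]
Here $a^{2}=1-\zeta\chi(r)$ with $0\leq\zeta<1$, and $\chi$ is a logarithmic cut-off, equal to $1$ near $r=0$, with $|r\chi'|$ small. Formula (5.3) and the concavity of $\mathsf{E}$ give
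\[
S(g'',Z'')\geq a^{2}S(\og,Z)+(1-a^{2})\mathsf{E}(\nabla^{\top}w)-C|r\chi'|\geq 0.7\delta.
\]
Let $\zeta\to 1$ and use the coordinate $\rho=r/\sqrt{1-\zeta}$. On any bounded interval, $(g'',Z'')$ converges to $(\psi^{2}d\rho^{2}+\gamma_{0},\nabla^{\top}w)$ with coefficients frozen at $\Sigma$. After a small perturbation they agree on as long an interval as we wish.

It remains to turn this cylinder into a product. Let $\varphi=w+\log\psi$ on $\Sigma$, with a constant subtracted so that $\varphi\leq 0$. On the cylinder
\[
S=S(\gamma_{0},\varphi)-\tfrac12|d\log\psi|^{2}.
\]
First deform $\log\psi$ linearly to zero, keeping $\varphi$ fixed. Then replace $(\gamma_{0},\varphi)$ by $(e^{2t'\varphi/(n-2)}\gamma_{0},(1-t')\varphi)$, $0\leq t'\leq 1$. By the conformal change formula $S$ stays at least $0.8\delta$ throughout. The result is a product $h+d\rho^{2}$ with zero vector field, so $R_{h}>0$. Perform this deformation with a parameter that varies slowly in $\rho$ and vanishes near the ends of the interval. Then $S\geq 0.6\delta$ at all stages, and (4.1) completes the proof. Q.E.D.\medskip

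\textbf{Lemma 5.3.} \textit{The walls of an upper neck and a lower neck have the same class in $R_{n}(X)$.}\medskip

\textit{Proof.} Make both modifications of $\og$. Take the region between the two walls and attach infinite product cylinders, to obtain a complete manifold $Y$. Recall that if $\sum\chi_{i}^{2}=1$, then the quadratic form of $L$ at $\phi$ is the sum of its values at $\chi_{i}\phi$, minus $2\sum\int|d\chi_{i}|^{2}\phi^{2}$. We apply this on $\{|f|\leq T\}$, where $|df|\leq 1$, and on the two collars. Test functions supported in the collars show that $L\geq\delta/2-C/T^{2}$ on the infinite cylinders. It follows that $L\geq\delta/4$ on $Y$.

Solve $L\phi=\chi$ in $W^{1,2}(Y)$, where $\chi\geq 0$ has compact support and $\chi+R/2>0$. Then $\phi\geq 0$, and $\phi$ decays at infinity together with its derivatives. After cutting $\phi$ off far out we still have $L(1+\phi)>0$. By (2.5) with $\Lambda=0$, multiplying the metric by $(1+\phi)^{4c}$ gives positive scalar curvature, and the ends are unchanged. Q.E.D.\medskip

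\textbf{Theorem 5.4.} \textit{For $5\leq n\leq 10$ the map $\mathcal{C}$ is bijective.}\medskip

\textit{Proof.} Any data lie in the component of their Jang band. Deform the metric of this band as in Lemma 5.2, and enlarge $X_{\pm}$ up to the product collar. This shows that $\mathcal{C}$ is onto.

Next consider a path in $\mathcal{D}(X)$, and choose $\delta,T,\tau$ uniformly along it. By Lemmas 5.2 and 5.3, all necks of a given Jang graph have the same class in $R_{n}(X)$. A neck of one graph is also a neck of all nearby graphs, once its metric is interpolated near $\partial U$. So this class is constant along the path. To prove injectivity, it now suffices to find data in $\mathcal{C}(\Omega,h)$ whose class is $[\Omega,h]$ for all small $\tau$.

Let $g=h+d\rho^{2}$ on a long collar $|\rho|\leq l$, with $\rho>0$ inside $\Omega$. Take the data $\mathsf{U}(g,0,\Lambda)=(g,-c\Lambda g)$, with $\Lambda$ as in Section 4. We choose $\Lambda$ odd and nondecreasing in $\rho$, positive for $\rho>0$, and equal to a large constant from $\rho=l-1$ onwards. Given $\epsilon>0$, let $f_{0}(\rho)$ be such that $a=f_{0}'/\sqrt{1+f_{0}'^{2}}$ satisfies
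\[
a(\epsilon)=1,\qquad a'(\epsilon)<0,\qquad -\Lambda/2\leq a'\leq 0,\qquad a=0\ \text{ near }\rho=l.
\]
Extend $f_{0}$ by a constant over the rest of $\Omega-\{\rho<\epsilon\}$. It is bounded and has infinite slope at $\rho=\epsilon$, so $f-f_{0}$ has an interior minimum. At that point (2.1) gives $-\Lambda/2\leq-\Lambda+2\tau f/W$. Hence $f\geq\Lambda(\epsilon)/4\tau-\operatorname{osc}f_{0}$ on this region.

By this and the symmetric estimate, the subgraphs of $f$ converge to $\Omega\times\mathbb{R}$ as $\tau\to 0$. Graphs of bounded mean curvature are uniformly almost minimizing [10]. So by the regularity theorem and Schauder estimates, the graphs converge smoothly on bounded sets to the cylinder over $(\partial\Omega,h)$. A small perturbation of $\og$ then gives an upper neck whose wall is isotopic to $(\Omega,h)$. Q.E.D.

\section{The Vacuum Constraints}

We now show that $\pi_{0}\mathcal{V}(M)\cong\pi_{0}\mathcal{D}(X)$ in every dimension $n\geq 5$. As in [21], the passage between $M$ and $X$ is conformal. Put $c_{n}=\frac{2(n-1)}{n-2}$. For $u>0$ the data $u\cdot(g,k)=(u^{4/(n-2)}g,u^{2/(n-2)}k)$ have densities
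\[
u^{-4/(n-2)}(\mu-c_{n}\Delta u/u),\qquad u^{-2/(n-2)}(J+c_{n}k(\nabla u)/u).
\]
They satisfy the strict dominant energy condition exactly when
\[
\mathcal{N}(u):=-c_{n}\Delta u+\mu u-|uJ+c_{n}k(\nabla u)|>0.
\]
The operator $\mathcal{N}$ is concave and homogeneous. Its positivity is therefore preserved by sums. It is also preserved by smoothed minima, meaning concave, nondecreasing, homogeneous functions of $(u_{1},u_{2})$ which equal the minimum when $u_{1}/u_{2}\notin[\frac12,2]$.

Data on $X$ will be called \textit{standard} if, near $o$, $k=0$ and $g$ is conformal to $|dz|^{2}$.\medskip

\textbf{Lemma 6.1.} \textit{Each component of $\mathcal{D}(X)$ contains standard data. Any two standard data in one component are joined by a path which is standard on a fixed neighborhood of $o$. The same holds if one only requires $k=0$ near $o$.}\medskip

\textit{Proof.} Given a path, apply an isotopy so that $g_{t}(o)$ is a multiple of $|dz|^{2}$. This can be done with positive symmetric linear maps near $o$, and so trivially at standard endpoints. Interpolate to $((\det g_{t})^{1/n}|dz|^{2},0)$ on $|z|\leq\rho$, using a cut-off supported in $|z|\leq 2\rho$. This changes $\mu$ and $J$ by $O(\rho^{-1})$. Let $u=1+\epsilon\chi(|z|^{2}+\rho^{2})^{-1/4}$, where $\chi$ is a fixed cut-off. On a fixed ball, $-\Delta u\geq C^{-1}\epsilon(|z|^{2}+\rho^{2})^{-5/4}$. Hence $\mathcal{N}(u)>0$ if $\epsilon$ and then $\rho$ are small. At a standard endpoint the interpolation has no effect, and $u$ may be deformed linearly to $1$. For the last assertion, cut off $k$ alone. Q.E.D.\medskip

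Extend $r=|x|$ to a positive function on $M$. Let $\mathcal{P}$ be the open set of asymptotically flat data which admit a smooth $u\in C^{2,\alpha}_{-q}$ with $u\geq C^{-1}r^{-q}$ and $\mathcal{N}(u)\geq C^{-1}r^{-2-q}$.\medskip

\textbf{Lemma 6.2.} \textit{All asymptotically flat data with $\mu\geq|J|$ belong to $\mathcal{P}$, and $\pi_{0}\mathcal{P}\cong\pi_{0}\mathcal{D}(X)$.}\medskip

\textit{Proof.} The inequality $-\Delta u>|k||\nabla u|$ holds for $u=r^{-q}$ on some region $r\geq r_{0}$. Take $r_{0}\ll r_{1}\ll r_{2}$, and solve $\Delta\phi=-1$ on $\{r\leq r_{2}\}$ with zero boundary values. If $C$ is large then the inequality also holds for $r_{1}^{-q}+\epsilon(1-e^{-C\phi})$. A smoothed minimum on $r_{0}\leq r\leq r_{2}$ joins the two functions, and this proves the first assertion.

Given data in $\mathcal{P}$, interpolate to the Euclidean data on $R\leq r\leq 2R$. This changes $\mathcal{N}(u)$ by $O(r^{-2-2q})$, so for large $R$ the linear path to the new data stays in $\mathcal{P}$. On $r\geq 2R$, replace $u$ by its smoothed minimum with a large multiple of $(1+r^{2})^{(2-n)/2}$. The resulting conformal data extend to a standard element of $\mathcal{D}(X)$. The conformal factors with this property form a convex set, and the construction is stable under small changes of $R$ and of the data. We thus have a map $\pi_{0}\mathcal{P}\to\pi_{0}\mathcal{D}(X)$.

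Conversely, standard data have the form $u\cdot d$, where $d$ is Euclidean near infinity. The function $u+\epsilon\chi r^{-q}$, with $\chi$ a cut-off equal to $1$ near infinity, shows that $d\in\mathcal{P}$. This applies equally to paths, so the map is bijective by Lemma 6.1. Q.E.D.\medskip

High frequency gravitational waves behave like null dust. This was observed by Burnett [4], and carried out for the constraint equations by Touati [30]. We need a version for paths of large data.\medskip

\textbf{Proposition 6.3.} \textit{Let $d_{t}$ be a path of asymptotically flat data with densities}
\[
(\mu_{t}^{*},J_{t}^{*})+\epsilon(t)^{2}(\widehat{\mu}_{t},\widehat{J}_{t}),\qquad \widehat{\mu}_{t}>|\widehat{J}_{t}|.
\]
\textit{Assume that $\epsilon$ is continuous, that both pairs are continuous in $C^{0,\alpha}_{-2-q}$, and that all these objects are continuous in $C^{\infty}_{loc}$. Then there is a path of asymptotically flat data $u_{t}\cdot(g_{t}',k_{t}'')$, equal to $d_{t}$ whenever $\epsilon(t)=0$, with densities $(u_{t}^{-4/(n-2)}\mu_{t}^{*},u_{t}^{-2/(n-2)}J_{t}^{*})$. The metrics $g'_{t}$ can be taken uniformly as close as desired to those of $d_{t}$.}\medskip

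\textit{Proof.} Given data $(g,k)$, let $\varphi$ be a locally defined function with $d\varphi\neq 0$. Let $e$ be a trace free symmetric tensor of unit norm with $e(\nabla\varphi)=0$. For a compactly supported amplitude $a$, add to $g$ and $k$ the terms
\begin{equation}
\frac{2a\cos(\lambda\varphi)}{\lambda|d\varphi|}\,e,\qquad -a\sin(\lambda\varphi)\,e.
\end{equation}
The conditions on $e$ remove all terms of order $\lambda$ from $\mu$ and $J$. What remains is a trigonometric polynomial in $\lambda\varphi$, up to $O(\lambda^{-1})$. The second fundamental form of the level sets of $\varphi$ changes to leading order by $\Pi=-a\sin(\lambda\varphi)e$, as does $k$. The only new terms with nonzero mean are thus $-|\Pi|^{2}$ in $\mu$ and $-|\Pi|^{2}d\varphi/|d\varphi|$ in $J$. So as $\lambda\to\infty$ the densities stay bounded, and converge weakly to $(\mu,J)-\frac{a^{2}}{2}(1,d\varphi/|d\varphi|)$.

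A timelike covector is a positive combination of a basis of null covectors. Locally we may use null covectors of the above form, with $\varphi$ linear in a chart, and the coefficients are then smooth and positive. Let $\chi$ be a cut-off equal to $1$ on a large compact set. With a partition of unity by squares, a finite sum of waves (6.1) subtracts $\chi^{2}\epsilon^{2}(\widehat{\mu},\widehat{J})$ in the weak limit. Here we multiply the phases by constants so that $d(\varphi_{i}\pm\varphi_{j})\neq 0$, which makes the cross terms tend weakly to zero. We do this for all data $(g,k)=d_{t}+\zeta$, smoothly in $\zeta$, where $\zeta$ lies in a small ball of a finite dimensional space $\mathcal{Z}$ of smooth compactly supported tensors. Call the result $(g',k')$.

For a vector field $Y$ let $k''=k'+\mathcal{L}_{Y}g-c(\dv_{g}Y)g$, and let $u=1+\phi$. We must solve
\[
-c_{n}\Delta_{g'}u+(\mu(g',k'')-\mu^{*})u=0,\qquad J(g',k'')+c_{n}k''(\nabla u)/u=J^{*}.
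\]
This system has the form $\mathsf{L}_{\lambda}(\phi,Y)+\mathsf{F}_{\lambda}(\phi,Y,\zeta)=0$, where $\mathsf{F}_{\lambda}$ contains at most first derivatives of $(\phi,Y)$. The coefficients of $\mathsf{L}_{\lambda}$ converge uniformly to those of $\mathsf{L}=(-c_{n}\Delta_{g},\Delta_{g})$, which is invertible on weighted spaces with decay rate in $(0,n-2)$. Nothing depends on $\lambda$ outside the support of $\chi$. Fix $\frac{n-2}{2}<q'<q''<q$, let $\mathcal{B}=C^{1,\alpha}_{-q'}$, and consider the map
\[
\mathsf{G}_{\lambda}=(\phi,Y)+\mathsf{L}_{\lambda}^{-1}\mathsf{F}_{\lambda}(\phi,Y,\zeta)
\]
from a small ball in $\mathcal{B}\times\mathcal{Z}$ to $\mathcal{B}$.

The map $\mathsf{L}_{\lambda}^{-1}\mathsf{F}_{\lambda}$ and its first two derivatives are uniformly bounded with values in $W^{2,p}_{-q''}$, which embeds compactly in $\mathcal{B}$ for large $p$. Bounded sets in $\mathcal{B}$ are precompact in $C^{1}_{loc}$. The weak convergence above therefore implies that $\mathsf{G}_{\lambda}$ converges uniformly, and by interpolation in $C^{1}$ on a smaller ball, all uniformly in $t$. The limit corresponds to the system without waves, with $\chi^{2}\epsilon^{2}(\widehat{\mu},\widehat{J})$ added to $(\mu^{*},J^{*})$. Since $q'<q$, these limits converge in $C^{1}$, as $\chi$ exhausts $M$, to a map $\mathsf{G}$ with $\mathsf{G}(0)=0$.

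The derivative of $\mathsf{G}$ at $0$ with respect to $(\phi,Y)$ is the identity plus a compact operator. The derivative with respect to $\zeta$ is $\mathsf{L}^{-1}$ composed with the linearized constraint map. At any asymptotically flat data, the latter maps $W^{2,p}_{-q'}\times W^{1,p}_{-1-q'}$ onto $L^{p}_{-2-q'}$ ([8], [11]). By density and compactness of the path, we may choose $\mathcal{Z}$, before $\chi$ and $\lambda$, so that $D\mathsf{G}(0)$ is onto for all $t$. A partition of unity in $t$ provides a continuous family of right inverses.

The contraction mapping principle now gives a zero of $\mathsf{G}_{\lambda}$ for suitable $\chi$ and large $\lambda$. It is small, continuous in $t$, and equal to $0$ when $\epsilon(t)=0$. Since $2q'>q$, elliptic regularity shows that it is smooth and varies continuously in $C^{2,\alpha}_{-q}$. Q.E.D.

\section{Proof of Theorems 1.2 and 1.3}

By Theorem 5.4 and Lemma 6.2, Theorem 1.2 follows once we show that $\pi_{0}\mathcal{V}(M)\to\pi_{0}\mathcal{P}$ is bijective. This step is valid for all $n\geq 5$.

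Suppose that two vacuum data are joined by a path $d_{t}$ in the open set $\mathcal{P}$. We may take the path piecewise linear, and by convexity choose the functions $u_{t}$ in the definition of $\mathcal{P}$ continuously. Since $\mathcal{N}(1)=O(r^{-2-q})$, the data $(1+Au_{t})\cdot d_{t}$ satisfy $\mu>|J|$ for a large constant $A$. At both ends let $A$ decrease to zero. On these segments the densities are $A$ times a pair with $\widehat{\mu}>|\widehat{J}|$. Proposition 6.3, with $\mu^{*}=0$ and $J^{*}=0$, then gives a vacuum path with the same endpoints.

By Lemma 6.2 and the same conformal change, each component of $\mathcal{P}$ contains data with $\mu>|J|$ and with $k=0$ near infinity. Apply Proposition 6.3 to the constant path, with $\epsilon=t\in[0,1]$ and $(\mu^{*},J^{*})=(1-t^{2})(\mu,J)$. As $J$ has compact support, the resulting path satisfies the dominant energy condition. It therefore stays in $\mathcal{P}$, and it ends at vacuum data. Theorem 1.2 is proved.

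For Theorem 1.3 we may now work in $\mathcal{D}(S^{n})$. A closed spin $n$-manifold defines an element of $R_{n}(S^{n})$, and hence a wall in $S^{n}$. The metrics on such walls are of the kind studied by Carr [5]. The map $\widehat{\alpha}:\Omega_{n}^{Spin}\to KO_{n}$ is onto, and $KO_{n}$ is $\mathbb{Z}$ for $n\equiv 0,4$ and $\mathbb{Z}_{2}$ for $n\equiv 1,2$ mod $8$. So it suffices to prove that $\mathcal{C}[P_{0}]=\mathcal{C}[P_{1}]$ implies $\widehat{\alpha}(P_{0})=\widehat{\alpha}(P_{1})$.

Let $N$ be a simply connected spin manifold bordant to $P_{0}\sqcup-P_{1}$. Represent $\mathcal{C}[P_{0}]$ and $\mathcal{C}[P_{1}]$ on $S^{n}$, and $\mathcal{C}(-[P_{1}])$ on $N$, by data $(g,-c\Lambda g)$ built on walls with nonempty boundary. Arrange that $\Lambda$ vanishes near the middle of each collar, and that on $S^{n}$ the point $o$ lies there. By Lemma 6.1, the two data on $S^{n}$ are joined by a path with $k=0$ near $o$.

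Form the connected sum of this path with the fixed data on $N$, at $o$ and at a point in the middle of the collar of $N$. Since $k$ vanishes near both points, this is the Gromov--Lawson construction for a compact family of metrics [9], and it gives a path in $\mathcal{D}(N)$. At each endpoint, lengthen the product parts of the collars. The data then arise from a band whose set $K$ is the connected sum of the collars. Enlarging $X_{-}$ shows that their component is that of the disjoint union of the two walls. Thus on $N$
\[
\mathcal{C}([P_{0}]-[P_{1}])=\mathcal{C}(0).
\]
The first class is represented by $\Omega=N$ and the second by $\Omega=\emptyset$. By Proposition 4.1, the data $(g,-\lambda g)$ and $(g,\lambda g)$ lie in the same component for large $\lambda$. Theorem 1.1 then gives $\widehat{\alpha}(N)=0$, as required.

Lastly, if $(g,k)$ is maximal and vacuum, then $(g,tk)$ satisfies the dominant energy condition for $0\leq t\leq 1$. The construction of Lemma 6.2 takes $(g,0)$ to a metric of positive scalar curvature on $S^{n}$, which lies in the component $\mathcal{C}(0)$. Hence all maximal data belong to the component of the Euclidean data. This completes the proof of Theorem 1.3.

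\section*{References}

\begin{enumerate}\small
\item B. Ammann and J. Gl\"ockle, \textit{Dominant energy condition and spinors on Lorentzian manifolds}, arXiv:2103.11032.
\item E. Bombieri and E. Giusti, \textit{Harnack's inequality for elliptic differential equations on minimal surfaces}, Invent. Math., \textbf{15} (1972).
\item H. Bray and M. Khuri, \textit{P.D.E.'s which imply the Penrose conjecture}, Asian J. Math., \textbf{15} (2011).
\item G. Burnett, \textit{The high-frequency limit in general relativity}, J. Math. Phys., \textbf{30} (1989).
\item R. Carr, \textit{Construction of manifolds of positive scalar curvature}, Trans. Amer. Math. Soc., \textbf{307} (1988).
\item O. Chodosh and C. Li, \textit{Generalized soap bubbles and the topology of manifolds with positive scalar curvature}, Ann. of Math., \textbf{199} (2024).
\item O. Chodosh, C. Mantoulidis, and F. Schulze, \textit{Generic regularity for minimizing hypersurfaces in dimensions 9 and 10}, arXiv:2302.02253.
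\item J. Corvino and R. Schoen, \textit{On the asymptotics for the vacuum Einstein constraint equations}, J. Differential Geom., \textbf{73} (2006).
\item J. Ebert and G. Frenck, \textit{The Gromov--Lawson--Chernysh surgery theorem}, Bol. Soc. Mat. Mex., \textbf{27} (2021).
\item M. Eichmair, \textit{The Plateau problem for marginally outer trapped surfaces}, J. Differential Geom., \textbf{83} (2009).
\item M. Eichmair, L.-H. Huang, D. Lee, and R. Schoen, \textit{The spacetime positive mass theorem in dimensions less than eight}, J. Eur. Math. Soc., \textbf{18} (2016).
\item P. Gajer, \textit{Riemannian metrics of positive scalar curvature on compact manifolds with boundary}, Ann. Global Anal. Geom., \textbf{5} (1987).
\item R. Gicquaud and J. Gl\"ockle, \textit{On the topology of the space of vacuum initial data sets}, arXiv:2609.39987.
\item J. Gl\"ockle, \textit{On the space of initial values strictly satisfying the dominant energy condition}, Math. Ann., \textbf{388} (2024).
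\item J. Gl\"ockle, \textit{An enlargeability obstruction for spacetimes with both big bang and big crunch}, arXiv:2111.02656.
\item M. Gromov, \textit{Four lectures on scalar curvature}, arXiv:1908.10612.
\item M. Gromov and H. B. Lawson, \textit{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math., \textbf{111} (1980).
\item S. Hirsch and M. Lesourd, \textit{On the moduli space of asymptotically flat manifolds with boundary and the constraint equations}, arXiv:1911.02687.
\item M. Khuri, \textit{A Penrose-like inequality for general initial data sets}, Commun. Math. Phys., \textbf{290} (2009); see also its erratum and arXiv:1308.3591.
\item N. Korevaar, \textit{An easy proof of the interior gradient bound for solutions to the prescribed mean curvature equation}, Proc. Sympos. Pure Math., \textbf{45} (1986).
\item F. C. Marques, \textit{Deforming three-manifolds with positive scalar curvature}, Ann. of Math., \textbf{176} (2012).
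\item A. Phillips, \textit{Submersions of open manifolds}, Topology, \textbf{6} (1967).
\item D. R\"ade, \textit{Scalar and mean curvature comparison via $\mu$-bubbles}, Calc. Var. Partial Differential Equations, \textbf{62} (2023).
\item J. Rosenberg and S. Stolz, \textit{Metrics of positive scalar curvature and connections with surgery}, Ann. of Math. Stud., \textbf{149} (2001).
\item R. Schoen and S.-T. Yau, \textit{Proof of the positive mass theorem II}, Commun. Math. Phys., \textbf{79} (1981).
\item L. Simon, \textit{A strict maximum principle for area minimizing hypersurfaces}, J. Differential Geom., \textbf{26} (1987).
\item L. Simon, \textit{Theorems on Regularity and Singularity of Energy Minimizing Maps}, Birkh\"auser, 1996.
\item B. Smith and G. Weinstein, \textit{On the connectedness of the space of initial data for the Einstein equations}, Electron. Res. Announc. Amer. Math. Soc., \textbf{6} (2000).
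\item S. Stolz, \textit{Concordance classes of positive scalar curvature metrics}, preprint, University of Notre Dame, 1998.
\item A. Touati, \textit{High-frequency solutions to the constraint equations}, arXiv:2206.13062.
\item J. J. Zhu, \textit{First stability eigenvalue of singular minimal hypersurfaces in spheres}, Calc. Var. Partial Differential Equations, \textbf{57} (2018).
\end{enumerate}

\end{document}
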